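# The range of the complex Monge–Ampère operator on Cegrell's class $\mathcal F$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite positive measures on a bounded hyperconvex domain in $\mathbb C^n$, $n\ge2$, are Monge–Ampère measures of functions in Cegrell's class $\mathcal F$. The necessary and sufficient condition is that the pluripolar part of the measure be carried by a set of codimension at least two, in a sense defined by relative extremal functions. As applications, every finite measure on a product of two pluripolar sets is a Monge–Ampère measure, while the pluripolar part of a Monge–Ampère measure is singular to the Riesz measure of every plurisubharmonic function.

2020 Mathematics Subject Classification: Primary 32W20, Secondary 32U15.

Key words and phrases: complex Monge–Ampère operator, Cegrell's classes, pluripolar set.

## 1. Introduction

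Throughout, $\Omega\subset\mathbb C^n$ is a bounded hyperconvex domain and $n\ge2$. We ask for which finite positive measures $\mu$ the equation $(dd^cu)^n=\mu$ has a solution in Cegrell's class $\mathcal F$. Cegrell [Ce2] showed that there is one if $\mu$ vanishes on pluripolar sets. Khue and Hiep [KH] decomposed every mixed Monge–Ampère measure into a measure vanishing on pluripolar sets and a measure carried by the common poles of its potentials. The problem is to say which measures can occur as the second term.

Point masses occur, by Demailly [De] and Lelong [Le]. Åhag, Cegrell, Czyż and Hiep [ACCH] gave examples without atoms, and proved that a measure dominated by a Monge–Ampère measure is itself one. In [ACH] it is shown that pluripolar Monge–Ampère measures of a submanifold remain Monge–Ampère measures in the ambient space, and a non-existence theorem is proved for solutions with rotational symmetry. Comparison principles on pluripolar sets were obtained recently in [DH]. The existence problem for measures charging pluripolar sets is listed as open in Section 2.2 of [DGZ].

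Our main result, Theorem 4.1, solves this problem in $\mathcal F$: *a finite positive measure equals $(dd^cu)^n$ for some $u\in\mathcal F$ if and only if its pluripolar part is carried by a set of codimension at least two.* These sets are defined in 2.2. Roughly speaking, such a set lies in a set $\{\psi=-\infty\}$ and is approached at each of its points by another pluripolar set, disjoint from $\{\psi=-\infty\}$.

Section 3 contains the construction of solutions. We work with a smooth plurisubharmonic (psh) function $U$ and an approximate solution $v<U$ of the linear equation $dd^cv\wedge(dd^cU)^{n-1}=\mu$. Proposition 3.1 lowers $U$ until it almost agrees with $v$ where $(dd^cU)^{n-1}$ has its mass. The hypothesis on $\mu$ is used in Lemmas 3.2–3.4 to make $U$ very negative near the support of $\mu$ while changing $v$ little. Lemmas 3.5 and 3.6 then concentrate $(dd^cU)^{n-1}$ along a curve on which $v$ is almost subharmonic. Iteration gives Theorem 3.7. In Section 4 we prove necessity and complete the proof of Theorem 4.1. We then derive an existence result (Corollary 4.5) and an obstruction (Theorem 4.6).

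Several ideas come from elsewhere. The iteration is in the spirit of convex integration. Li and Xia [LX] also push mass to ever lower levels along a decreasing sequence, in their counterexample to the zero-mass conjecture. Lemma 3.4 uses Gaveau's diffusions [Ga] and Berman's approximation of envelopes [Be]. Lemma 3.6 combines periodic homogenization with a weak form of Donaldson's quantitative transversality [Do]. Theorem 4.6 was suggested by Yamaguchi's theorem on capacities of fibres [Ya].

## 2. Preliminaries

**2.1.** We normalize $dd^c=\frac i\pi\partial\bar\partial$ and put $\beta=dd^c|z|^2$. The total variation of a measure is written $\|\cdot\|$. A finite positive measure $\mu$ is the sum of a measure vanishing on pluripolar sets and a measure $\mu_s$ carried by a pluripolar set, its *pluripolar part*. We write $C_n$ for the Bedford–Taylor capacity and $\mathrm{PSH}^-$ for the psh functions $w\le0$, $w\not\equiv-\infty$. For a subset $A$ of a domain $D$ put
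$$h_{A,D}(z)=\sup\{w(z):\ w\in\mathrm{PSH}^-(D),\ w\le-1\text{ on }A\}.$$
No upper regularization is taken, so $h_{A,D}$ need not vanish when $A$ is pluripolar.

We use the following facts from [BT1], [BT2].

- For Borel $A\Subset\Omega$, the mass of $(dd^ch^*_{A,\Omega})^n$ is $C_n(A)$.
- If $A$ is plurifine open, then $h_{A,D}=h^*_{A,D}$.
- If $A_j$ increases to $A$ up to a pluripolar set, then $h^*_{A_j,D}\searrow h^*_{A,D}$.
- For $D\Subset\Omega$ and $w\in\mathrm{PSH}^-(\Omega)$, we have $C_n(D\cap\{w<-t\})\le C\|w\|_{L^1}/t$.
- Monge–Ampère products of bounded psh functions are local in the plurifine topology.

**2.2. Definition.** Let $\psi\in\mathrm{PSH}^-(\Omega)$ and let $E\subset\Omega$ be pluripolar. Denote by $Z(\psi,E)$ the set of points $x$ such that $\psi(x)=-\infty$ and
$$\lim_{b\to+\infty}h_{E\cap B(x,r)\cap\{\psi\ge-b\},\,\Omega}(x)=-1\quad\text{for every }r>0.$$
A set has *codimension at least two* if it is contained in some $Z(\psi,E)$.

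The model is $\{z_1=z_2=0\}$, with $\psi=\log|z_2|-C$ and $E=\{z_1=0\}$.

The condition is local. Let $R=\operatorname{diam}\Omega$, $A\subset B(a,r)\Subset B(a,s)\Subset\Omega$ and $t=\log(R/s)/\log(R/r)$. Then
$$h_{A,\Omega}\ge-t\ \text{ outside }B(a,s),\qquad h_{A,B(a,s)}\le h_{A,\Omega}+t\ \text{ in }B(a,s).\tag1$$
Indeed, $q=\log(|z-a|/R)/\log(R/r)$ competes for $h_{A,\Omega}$. So does $\max(w-t,q)$, extended by $q$, whenever $w$ competes for $h_{A,B(a,s)}$.

**2.3.** The class $\mathcal E_0$ consists of the bounded psh functions with boundary values $0$ and finite Monge–Ampère mass. Decreasing limits of sequences in $\mathcal E_0$ with bounded masses form $\mathcal F$. The functions in $\mathrm{PSH}^-(\Omega)$ that agree locally with functions of $\mathcal F$ form $\mathcal E$. We need the following results.

a) ([Ce2], [Bl]) $\mathcal F$ and $\mathcal E$ are convex cones, stable under passing to larger functions in $\mathrm{PSH}^-$. Membership in $\mathcal E$ is local. Monge–Ampère products on $\mathcal E$ are continuous along decreasing sequences. Integration by parts is allowed in $\mathcal F$, and for $u_j\in\mathcal F$, $h\in\mathrm{PSH}^-$,
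$$\int -h\,dd^cu_1\wedge\dots\wedge dd^cu_n\le\prod_j\Big(\int-h\,(dd^cu_j)^n\Big)^{1/n}.\tag2$$
A finite positive measure vanishing on pluripolar sets equals $(dd^cu)^n$ for some $u\in\mathcal F$.

b) (Theorems 3.7, 4.1 and 4.5 in [KH]) If $u_j\in\mathcal F$ have bounded masses, then $(\limsup u_j)^*\in\mathcal F$. For $u_1,\dots,u_n\in\mathcal E$, the measure $dd^cu_1\wedge\dots\wedge dd^cu_n$ is unchanged on $\{u_1>-t\}$ when $u_1$ is replaced by $\max(u_1,-t)$. Its pluripolar part is carried by $\{u_1=\dots=u_n=-\infty\}$.

c) (The subsolution theorem and Lemma 4.1 in [ACCH]) If $0\le\mu\le(dd^cw)^n$ with $w\in\mathcal F$, then $\mu=(dd^cu)^n$ for some $u\in\mathcal F$. The pluripolar part of $dd^cu_1\wedge\dots\wedge dd^cu_n$ can only increase when the $u_j\in\mathcal E$ are replaced by smaller functions in $\mathcal E$.

d) ([CZ]) If $D\Subset\Omega$ is hyperconvex and $u\in\mathcal F(D)$, there is $w\in\mathcal F(\Omega)$ with $w\le u$ on $D$.

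**2.4.** The functions $k^{-1}\log|f|$, with $f$ holomorphic, are dense in $\mathrm{PSH}(\Omega)$ for the $L^1_{loc}$ topology (Theorem 4.2.13 in [Hö]). Convergence of psh functions in $L^1_{loc}$ implies convergence in $m$-measure for every finite measure $m$ vanishing on pluripolar sets (apply the proof of Lemma 5.2 in [Ce1] to truncations).

We write $\max_\eta(x,y)=\eta\max_1(x/\eta,y/\eta)$ for a regularized maximum. It is smooth, convex and increasing, and commutes with adding a constant to both entries. It lies between $\max$ and $\max+\eta$, and equals $\max$ when $|x-y|\ge\eta$.

**2.5.** Let $B$ be the unit ball and $\mathcal H$ the set of smooth strictly psh functions near $\overline B$. For a smooth psh function $U$ put
$$S_U=(dd^cU)^{n-1},\qquad L_Uv=dd^cv\wedge S_U.$$
For $U\in\mathcal H$ the operator $L_U$ is symmetric and elliptic. Given a finite positive measure $\sigma$ on $B$, let $G_U\sigma\ge0$ be its Green potential, so that $L_UG_U\sigma=-\sigma$. If $w$ is smooth and $w\le0$ on $\partial B$, then
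$$\int_BG_U\sigma\;L_Uw\le\int-w\,d\sigma,$$
with equality if $w=0$ on $\partial B$. In particular,
$$\int_BG_U\sigma\;S_U\wedge\beta=\int(1-|z|^2)\,d\sigma.\tag3$$
The *$U$-diffusion* is the diffusion with generator $L_U/(dd^cU)^n$, stopped on $\partial B$. Along it, smooth psh functions are submartingales. When it starts from $\sigma$, its occupation measure in $B$ is $G_U\sigma\,(dd^cU)^n$.

## 3. Some approximation theorems

In this section $\overline B\subset\Omega$, and $\mu$ is a probability measure with compact support in $B\cap Z(\psi,E)$.

A *pair* $(U,v)$ consists of $U\in\mathcal H$ and a function $v=v_0-G_U(\mu|_K)$, where $v_0\in C^\infty(\overline B)$ and $K\subset\operatorname{supp}\mu$ is compact, such that $v<U<0$ on $\overline B$. Thus $L_Uv=\mu|_K+\nu$ with $\nu$ smooth. Put
$$I(U,v)=\|L_Uv-\mu\|,\qquad J(U,v)=\int_B(U-v)\,S_U\wedge\beta,\qquad c(v)=\max_{\partial B}|v|.$$

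**3.1. Proposition.** *For every pair $(U,v)$ and every $\eta>0$ there is a pair $(U',v')$ such that*
$$U'\le U,\qquad I(U',v')\le I(U,v)+\eta,\qquad c(v')\le c(v)+\eta,\qquad J(U',v')\le\eta.$$

The proof needs five lemmas. The hypothesis on the support of $\mu$ enters through the first.

**3.2. Lemma.** *Let $K\subset\operatorname{supp}\mu$ be compact and $\epsilon>0$ small. There are a compact set $K_1\subset K$ with $\mu(K\setminus K_1)<\epsilon$, a smooth psh function $-1\le h\le0$ near $\overline B$, and a smooth function $0\le\chi\le1$ supported within distance $\epsilon$ of $K$, such that:*

i) *$h\ge-\epsilon$ on $\partial B$, $\int_B|h|\beta^n<\epsilon$, and $\int_B(dd^ch)^l\wedge\beta^{n-l}<\epsilon$ for $1\le l\le n$.*

ii) *If $y\in\operatorname{supp}\chi$, then $h(y)<-1+\epsilon$, and there is a smooth psh function $p$ on $B$ with $p(y)>-3\epsilon$ and $p\le h$ outside $B(y,3\epsilon)$.*

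iii) *If $x\in K_1$ and $w\le-\chi$ is psh on $B(x,2\epsilon)$, then $w(x)<-1+2\epsilon$.*

*Proof.* Take $\phi\in\mathrm{PSH}^-(\Omega)$ with $\phi=-\infty$ on $E$. Take a ball $B\Subset B'\Subset\Omega$ so close to $B$ that $h_{A,B'}\ge-\epsilon$ near $\partial B$ for all sets $A$ within distance $\epsilon$ of $K$. Choose $r<\epsilon$ such that (1) holds with $s=\epsilon$ and $t\le\epsilon$. Cover $K$ by balls $D_i=B(x_i,r)$ with $x_i\in K$, $1\le i\le m$.

Call $A\subset D_i$ *rich* if the set
$$\{x\in K\cap D_i:\ h_{A,B(x_i,\epsilon)}(x)<-1+2\epsilon\}\tag4$$
has outer $\mu$-measure greater than $\mu(K\cap D_i)-\epsilon/m$. By 2.1, if plurifine open sets increase to a rich plurifine open set up to a pluripolar set, then one of them is rich.

The sets $\{\psi<-b\}$ are open and contain $K$. So Definition 2.2 and (1) allow us to choose successively $1=b_1<b_2<\dots<b_{m+1}$ such that
$$E\cap D_i\cap\{-\epsilon b_{i+1}<\psi<-b_i\}$$
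is rich. This set stays rich, and becomes plurifine open, if $E$ is replaced by any set $\{\phi<-a\}$. Starting from an arbitrarily large $a_m$, we can therefore choose successively $a_m<a_{m-1}<\dots<a_0$ such that
$$G_i=D_i\cap\{-\epsilon b_{i+1}<\psi<-b_i\}\cap\{-\epsilon a_{i-1}<\phi<-a_i\}$$
is rich.

Put $p_i=\psi/b_{i+1}+\phi/a_{i-1}$. Then $p_i>-2\epsilon$ on $G_i$. On $G_j$ we have $p_i\le-1$, because of the first term if $j>i$ and of the second if $j<i$. Let $G=\bigcup G_i$ and $h_0=h_{G,B'}$. By (1),
$$h_0\ge p_i+h_{D_i,\Omega}\ge p_i-\epsilon\quad\text{outside }B(x_i,\epsilon).$$
Let $h$ and $\tilde p_i$ be the convolutions of $h_0$ and $p_i$ with the same radial kernel. We have $h_0\ge\phi/a_m$, and the capacity of $G$ is $O(1/a_m)$. Hence, by (2), i) holds if $a_m$ is large and the kernel is narrow enough.

As the kernel shrinks, $G_i\cap\{h<-1+\epsilon\}$ increases to $G_i$. So for a narrow kernel the open set
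$$\tilde G_i=D_i\cap\{h<-1+\epsilon\}\cap\{\tilde p_i>-2\epsilon\}$$
is rich, and so is some open $A_i\Subset\tilde G_i$. Choose $\chi$ supported in $\bigcup\tilde G_i$ and equal to $1$ on $\bigcup A_i$. Then ii) holds with $p=\tilde p_i-\epsilon$. Choosing $K_1$ in the union of the sets (4) for $A=A_i$, we get iii). ∎

**3.3. Lemma.** *Let $U\in\mathcal H$ and let $\Psi_j\le0$ be smooth and psh near $\overline B$. Let $\sigma_j,\sigma$ be finite positive measures on $B$ such that $\sigma_j\to\sigma$ weakly on $\overline B$ and $\int|\Psi_j|\,d\sigma_j\to0$. Then $G_{U+\Psi_j}\sigma_j\to G_U\sigma$ in $L^1(B)$.*

*Proof.* Put $g_j=G_{U+\Psi_j}\sigma_j$ and $S_j=S_{U+\Psi_j}\ge S_U$. Since
$$(S_j-S_U)\wedge dd^cU\le(n-1)\,dd^c\Psi_j\wedge S_j,$$
2.5 shows that the mass of $g_j(S_j-S_U)$ is at most $C\int|\Psi_j|\,d\sigma_j$. Hence $\int g_jL_Uw\to-\int w\,d\sigma$ for every smooth $w$ vanishing on $\partial B$. This gives $g_j\to G_U\sigma$ as distributions.

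The Dirichlet integral of $\min(g_j,t)$ with respect to $S_j$, and so with respect to $S_U$, is at most $t\|\sigma_j\|$. By Sobolev's inequality, $\{g_j>t\}$ has volume $O(t^{-n/(n-1)})$. Together with Rellich's theorem, this shows that $(g_j)$ is relatively compact in $L^1$. ∎

**3.4. Lemma.** *Let $(U,v)$ be a pair and $\eta>0$. There are $\Phi\in\mathcal H$ and a pair $(U_1,v_1)$, with $L_{U_1}v_1=\mu|_{K_1}+\nu_1$ and $\nu_1>0$ on $\overline B$, such that $\Phi\le U_1\le U$ near $\overline B$, $\Phi=U_1$ near $K_1$, and*
$$I(U_1,v_1)\le I(U,v)+\eta,\qquad c(v_1)=c(v),\qquad\int_B(\Phi-v_1)^+S_{U_1}\wedge\beta<\eta.$$

*Proof.* Write $L_Uv=\mu|_K+\nu$ and $c=c(v)$. Replace $\nu$ by a larger smooth strictly positive measure of mass less than $\|\nu\|+\eta/2$. Replace $v$ by $-g-c$, where $g=G_U(\mu|_K+\nu)$; this lowers $v$. Fix $\delta>0$ and $M>c$ such that
$$v\le U-2\delta,\qquad\int_B(g+c-M)^+S_U\wedge\beta<\eta.$$
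Take $K_1,h,\chi$ from Lemma 3.2. Limits below are as $\epsilon\to0$, and the constants $C$ do not depend on $\epsilon$.

a) *A diffusion that leads from $K_1$ to $\operatorname{supp}\chi$.* Put $f=U-\epsilon\chi$. By [CKNS], for $\lambda>0$ there is a strictly psh $W\in C^\infty(\overline B)$ with
$$(dd^cW)^n=e^{\lambda(W-f)}(dd^cU)^n,\qquad W=U\ \text{ on }\partial B.$$
The maximum principle gives $U-\epsilon\le W\le U$ and, for large $\lambda$, $W\le f+\epsilon^2$. On $O=\{W<f-\epsilon^2\}\Subset B$ we have $(dd^cW)^n\le e^{-\lambda\epsilon^2}(dd^cU)^n$, so the smallest eigenvalue of $dd^cW$ is uniformly small there. We fix $\lambda$ so large that also $L_WW\le\epsilon^2L_W|z|^2$ on $O$.

Let $x\in K_1$ and let $l$ be the affine function tangent to $U$ at $x$. Then $W-l\le C\epsilon^2-\epsilon\chi$ on $B(x,2\epsilon)$. By Lemma 3.2 iii),
$$W(x)\le U(x)-\epsilon+C\epsilon^2.$$
Let $Y$ be the first point outside $O$ of the $W$-diffusion started at $x$. Then $\mathbb Ef(Y)\le\mathbb EW(Y)+\epsilon^2\le W(x)+2\epsilon^2$. Therefore
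$$\mathbb E[U(Y)-U(x)]+\epsilon\,\mathbb E[1-\chi(Y)]\le C\epsilon^2.$$
The first term is at least $C^{-1}\mathbb E|Y-x|^2$, since $U$ is strictly psh. Thus
$$\mathbb E|Y-x|^2\le C\epsilon^2,\qquad\mathbb P(Y\notin\operatorname{supp}\chi)\le C\epsilon,\qquad\mathbb E[1+h(Y)]\le C\epsilon.$$
Now $1+h$ is a nonnegative submartingale. Hence $h<-3/4$ on $K_1$, and with probability at least $1-C\epsilon$ the path stays in $\{h<-3/4\}$ until it reaches $Y$.

b) *Definition of $\Phi$ and $U_1$.* Fix a smooth convex increasing function $\theta$, equal to $-1$ on $(-\infty,-1/4]$ and linear near $0$, with $\theta(0)=0$. Put
$$\Phi={\max}_\epsilon(W-4\epsilon,\ U+8\epsilon h)-M,\qquad U_1=\Phi+M(1+\theta(h)),\qquad\Psi=8\epsilon h+M\theta(h).$$
The function $\Psi$ is psh and $Ch\le\Psi\le0$. Moreover
$$U_1=\Phi=W-4\epsilon-M\ \text{ on }\{h\le-3/4\},\qquad U_1=U+\Psi\ \text{ on }\{h\ge-1/4\}.$$
Near $\partial B$ the maximum equals its second entry. So $\Phi,U_1\in\mathcal H$, $\Phi\le U_1\le U$, $\Phi\le-M$, and $\Phi=U_1$ near $K_1$.

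c) *Estimate of the Green potential.* Start the $U_1$-diffusion from $\mu|_{K_1}$. It agrees with the $W$-diffusion while $h<-3/4$. Keep only the paths that stay in this set up to $Y$ and have $Y\in\operatorname{supp}\chi$. Continue them until they leave $B(Y,3\epsilon)$, and let $\sigma$ be the distribution of their end points.

By a), $\sigma\to\mu|_K$ weakly. The submartingale $p$ of Lemma 3.2 ii) gives $\int|h|\,d\sigma\le3\epsilon$. By the strong Markov property, $G_{U_1}(\mu|_{K_1})\ge G_{U_1}\sigma$.

Next start the $(U+\Psi)$-diffusion from $\sigma+\nu$, and let $\sigma'$ be its first hitting distribution on $\{h\le-1/4\}$. Then $\|\sigma'\|\le4\int|h|\,d(\sigma+\nu)\to0$. Before the hitting time this diffusion agrees with the $U_1$-diffusion. Therefore
$$g_0:=G_{U_1}(\mu|_{K_1}+\nu)\ge G_{U+\Psi}(\sigma+\nu)-G_{U+\Psi}\sigma'\quad\text{a.e.}$$
By Lemma 3.3 and (3), the right side tends to $g$ in $L^1$. Hence
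$$(g-g_0)^+\to0\ \text{ in }L^1(B).\tag5$$

d) *Definition of $v_1$.* Near $\partial B$ the function $U_1-U$ is a bounded constant multiple of $h$. So Stokes' formula and Lemma 3.2 i) give $\int_B(dd^cU_1)^n\to\int_B(dd^cU)^n$. Also $dd^cU_1\ge dd^cU$ outside a set whose volume tends to $0$. It follows that $\|(dd^cU_1)^n-(dd^cU)^n\|\to0$.

Since $U_1\to U$ in measure and uniformly on $\partial B$, (5) shows that the compact set $X=\{-g_0-c\ge U_1-\delta\}$ misses $\partial B$ and has volume tending to $0$. Choose a smooth $\chi_1\ge0$, equal to $1$ near $X$, with $\int_B\chi_1(dd^cU_1)^n\to0$. Put
$$\nu_1=\nu+\chi_1(dd^cU_1)^n,\qquad g_1=G_{U_1}(\mu|_{K_1}+\nu_1),\qquad v_1=-g_1-c.$$
The function $v_1-U_1$ is less than $-\delta$ outside $X$ and is $L_{U_1}$-subharmonic near $X$. Hence it is at most $-\delta$ everywhere. So $(U_1,v_1)$ is a pair, and the bound on $I$ holds for small $\epsilon$.

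Finally, $(\Phi-v_1)^+\le g_1-\min(g_1,M-c)$. By (3),
$$\int g_1S_{U_1}\wedge\beta\to\int gS_U\wedge\beta.$$
By (5), and because $S_{U_1}\ge S_U$ outside a set of small volume,
$$\liminf\int\min(g_1,M-c)\,S_{U_1}\wedge\beta\ge\int\min(g,M-c)\,S_U\wedge\beta.$$
The last assertion of the lemma now follows from the choice of $M$. ∎

For the next two lemmas, $D$ is a ball, $U$ is smooth and strictly psh near $\overline D$, and $\omega=dd^cU$. Write
$$U(z)=\operatorname{Re}P_a(z)+|A_a(z-a)|^2+O(|z-a|^3),$$
where $P_a$ is a holomorphic quadratic polynomial and $A_a$ is linear, both smooth in $a$.

Our objects now depend on a large integer $k$. We call a sequence of functions or forms *tame* if each of its $C^m$ norms is bounded by a power of $k$. For holomorphic maps $F=F_k$ into $\mathbb C^{n-1}$ put
$$\Gamma=\{F=0\},\qquad N=|F|^2e^{-2kU},\qquad\varphi=k^{-1}\log|F|.$$
We call $F$ *transverse* if two conditions hold on a fixed neighbourhood of $\overline D$. First, $N$ is tame. Second, at each point $a$ either $N(a)\ge k^{-C}$, or the differential of $Fe^{-kP_a}$ at $a$ has a right inverse of norm at most $k^C$.

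Suppose that $F$ is transverse and $N(a)\le e^{-\sqrt k}$. By the inverse function theorem, $w=Fe^{-kP_a}$ and a suitable affine function $t$ map a neighbourhood of $a$ onto a polydisc of radius $k^{-C}$ centred at $0$. This map and its inverse are tame. We call these the *standard charts*.

**3.5. Lemma.** *Let $F$ be transverse, let $W$ be tame, and suppose that $V=\max_{1/k}(\varphi,W)$ is psh. Let $\alpha$ be a tame real $(1,1)$-form and $f$ a tame function with compact support in $\{W\le U-k^{-1/2}\}$. Then*
$$\int f\,\alpha\wedge S_V=k^{1-n}\int_\Gamma f\alpha+o(1),\qquad\int f\,|\alpha\wedge S_V|=k^{1-n}\int_\Gamma f|\alpha|+o(1).$$

*Proof.* Outside $\Gamma$ we have $(dd^c\varphi)^{n-1}=0$. So $S_V$ is supported in $\{\varphi\le W+1/k\}$, and $N\le e^{2-2\sqrt k}$ on the support of $fS_V$. A tame partition of unity reduces the problem to $O(k^C)$ standard charts. We take them so small that $k(W-\operatorname{Re}P_a)$ differs by at most $1$ from its value $\log r$ at $a$. Here $r\le e^{-\sqrt k}$.

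In such a chart,
$$V-\operatorname{Re}P_a={\max}_{1/k}\big(k^{-1}\log|w|,\ W-\operatorname{Re}P_a\big).$$
This equals the first entry for $|w|\ge e^2r$ and the second for $|w|\le e^{-2}r$. Hence the restriction of $S_V$ to each slice $t=\mathrm{const}$ is a positive measure of mass $k^{1-n}$.

On $\{|w|\le e^2r\}$ use the coordinates $(w/r,t)$. In them the coefficients of $S_V$ are $O(k^C)$, while $f$ and $\alpha$ differ by $O(k^Cr)$ from the pull-backs, under $(w,t)\mapsto t$, of their restrictions to $\Gamma$. The error in each chart is therefore $O(k^Ce^{-\sqrt k})$. ∎

**3.6. Lemma.** *There is a transverse sequence $F$ with the following property. Let $v$ have bounded derivatives of all orders on an open set $O\subset D$, and write $L_Uv=\lambda\omega^n$. Then there are tame functions $\xi\in C_c^\infty(O)$ such that $\xi\to0$ uniformly, $dd^c\xi$ is uniformly bounded, and for each compact $X\subset O$,*
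$$\int_{\Gamma\cap X}|dd^c(v+\xi)-\lambda\omega|=o(k^{n-1}).$$

*Proof.* a) *A periodic model.* Choose a lattice $\Lambda$ such that $\beta$ is the curvature form of a very ample line bundle on $\mathbb C^n/\Lambda$; a product of elliptic curves will do. By Bertini's theorem, $n-1$ general sections cut out transversally a smooth connected curve $\Gamma_0$. They lift to an entire map $\Theta(\zeta)$ into $\mathbb C^{n-1}$ for which $|\Theta|e^{-|\zeta|^2}$ is periodic.

The class of $\Gamma_0$ is that of $\beta^{n-1}$. So if $\alpha$ is a constant real $(1,1)$-form and $\alpha\wedge\beta^{n-1}=\lambda_\alpha\beta^n$, then $\int_{\Gamma_0}(\alpha-\lambda_\alpha\beta)=0$. As $\Gamma_0$ is connected, there is a smooth periodic function $\xi_\alpha$, linear in $\alpha$, such that
$$\alpha+dd^c\xi_\alpha=\lambda_\alpha\beta\quad\text{on }\Gamma_0.\tag6$$

b) *Patching.* Fix balls $D\Subset D_1\Subset D_2$ close to $D$. Consider the cubes $Q\subset D_2$ of a grid of side $k^{-2/5}$. For $Q$ with centre $a$ put $\zeta_Q=\sqrt kA_a(z-a)$ and $P_Q=P_a$. On $Q$,
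$$kU=k\operatorname{Re}P_Q+|\zeta_Q|^2+O(k^{-1/5}).$$
Choose $\chi_Q\in C_c^\infty(Q)$, equal to $1$ at distance at least $k^{-1/2}$ from $\partial Q$, with derivatives of order $j$ of size $O(k^{j/2})$. Put
$$\tilde F=\sum_Q\chi_Q\,\Theta(\zeta_Q)\,e^{kP_Q}.$$
We have $|\bar\partial\tilde F|^2e^{-2kU}\le Ck$, and $\bar\partial\tilde F$ is supported in a set of volume $O(k^{-1/10})$. Hörmander's $L^2$ estimate gives a holomorphic map $F$ with
$$\int_{D_1}|F-\tilde F|^2e^{-2kU}\beta^n\le Ck^{-1/10}.\tag7$$
By the Cauchy estimates on balls of radius $k^{-1/2}$, (7) implies that $N$ is tame near $\overline D$. It also implies that the map sending $a$ to the $1$-jet $j(a)$ of $Fe^{-kP_a}$ at $a$ is tame.

c) *Transversality.* Add to each component of $F$ an independent standard Gaussian function of the Bergman space of $D_2$ with weight $e^{-2kU}$, multiplied by $k^{-n}$. The Bergman density is $O(k^n)$ on $D_1$. So (7) persists, with a larger constant, with probability at least $1/2$.

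Hörmander's estimate with the additional weight $|z-a|^{-2n-2}$ shows that each $1$-jet of norm one is the jet at $a$ of some $fe^{-kP_a}$, where $f$ has Bergman norm at most $k^C$. Hence the Gaussian vector $j(a)$ has density at most $k^C$.

The jets with value $0$ and non-surjective differential form an algebraic set $\Sigma$ of complex codimension $(n-1)+2$. Thus the probability that (7) holds and $\operatorname{dist}(j(a),\Sigma)\le2s$ is at most $k^Cs^{2n+2}$. Sum this over a net of $k^Cs^{-2n}$ points, and let $s$ be a sufficiently high power of $1/k$. We obtain a map $F$ that satisfies (7) and has $\operatorname{dist}(j(a),\Sigma)\ge s$ for all $a$ near $\overline D$. It is transverse.

d) *The function $\xi$.* The functions $\max_{1/k}(\varphi,U-k^{-1/2})$ tend uniformly to $U$. So Lemma 3.5 gives
$$k^{1-n}[\Gamma]\to\omega^{n-1}.\tag8$$
Let $\alpha_Q$ be the value of $k\,dd^cv$ at the centre of $Q$, written in the coordinates $\zeta_Q$. These forms are bounded. Put
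$$\xi=k^{-1}\sum_{Q\subset O}\chi_Q\,\xi_{\alpha_Q}(\zeta_Q).$$
Only the integral estimate remains to be checked.

Tile each $Q$ by period cells of $\zeta_Q$, whose boundaries have zero area in $\Gamma_0$. Call a cell $\Pi$ *good* if $\chi_Q=1$ on its triple and the mean of $|F-\tilde F|^2e^{-2kU}$ over the triple is at most $k^{-1/20}$. By (7), the good cells fill $D$ up to volume $o(1)$.

On good cells, $\Gamma$ is uniformly $C^1$-close to $\Gamma_0$ in the coordinates $\zeta_Q$. Using (6), we get
$$k^{1-n}\int_{\Gamma\cap\Pi}\omega=(1+o(1))\int_\Pi\omega^n,$$
$$k^{1-n}\int_{\Gamma\cap\Pi}|dd^c(v+\xi)-\lambda\omega|=o(1)\int_\Pi\omega^n\qquad(\Pi\subset Q\subset O).$$
By the first relation and (8), the part of $\Gamma\cap X$ outside the good cells has area $o(k^{n-1})$. The integrand is bounded there, and the lemma follows. ∎

*Proof of Proposition 3.1.* It suffices to obtain the conclusions with $2\eta$ in place of $\eta$. Apply Lemma 3.4, and write $U,v,K,\nu$ for $U_1,v_1,K_1,\nu_1$. Put $\ell=U-\Phi$, which vanishes near $K$. Extend $v$ smoothly across $\partial B$. Choose a concentric ball $D\Supset B$ and $\delta,\lambda_0>0$ such that, near $\overline D$, the functions $U,\Phi$ are strictly psh and
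$$\ell\ge0,\qquad v\le U-5\delta,\qquad L_Uv=\lambda\omega^n\ \text{ with }\lambda\ge\lambda_0\text{ outside }K.$$
Take $F$ and $\xi$ from Lemma 3.6, with $O=D\cap\{\ell>0\}$.

a) *We make $v$ subharmonic on $\Gamma$.* On $\Gamma\cap O$ write $dd^c(v+\xi)=\lambda_k\omega$. The function $\lambda_k$ is bounded and tame. Choose a smooth $\vartheta\ge0$ with $\vartheta(s)=0$ for $s\ge\lambda_0/2$ and $s+\vartheta(s)\ge\lambda_0/4$ for all $s$. Choose a smooth $0\le\chi\le1$, equal to $0$ on $\{\ell\le\delta/4\}$ and to $1$ on $\{\ell\ge\delta/2\}$. Put $\gamma=\chi\,\vartheta(\lambda_k)$.

Let $\Gamma'=\Gamma\cap B(0,R)$, where $R>1$ is close to $1$. By Lemma 3.6, $\int_{\Gamma'}\gamma\omega=o(k^{n-1})$. Solve $dd^ce=\gamma\omega$ on $\Gamma'$ with boundary values $0$. Then $C(|z|^2-R^2)\le e\le0$, with $C$ independent of $R$ and $k$. Also
$$\int_{\Gamma'}|e|\,\beta=\int_{\Gamma'}(R^2-|z|^2)\gamma\omega,\qquad\int_{\Gamma'}de\wedge d^ce\le\int_{\Gamma'}|e|\gamma\omega.$$
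By (8) and the Cauchy–Schwarz inequality,
$$\int_{\Gamma'}\big(|e|\,\beta+|dd^c(\chi e)|\big)=o(k^{n-1}).\tag9$$

Interior estimates in the standard charts show that $e$ is tame on $\Gamma$ near $\overline B$. Extend it independently of $w$ in each chart and glue with tame cut-off functions. If $R$ was fixed close enough to $1$, we obtain a tame function $e\le0$ near $\overline B$ with $e\ge-\eta$ on $\partial B$. Put
$$v'=v+\xi+\chi e.$$
Then $dd^cv'\ge\lambda_0\omega/4$ on the curve $\Gamma\cap\{\ell>\delta/2\}$.

b) *Definition of $U'$.* Let $\kappa:[0,\infty)\to[0,1]$ be smooth, equal to the identity near $0$ and constant near $\infty$. Put
$$V=v'+\delta\kappa(k^AN)+k^{-1},\qquad W={\max}_{1/k}(V,\ \Phi+k^{-1/2}),\qquad U'={\max}_{1/k}(\varphi,W).$$
At points of $\Gamma$ the form $dd^cN$ is semipositive, and it is at least $k^{-C}$ in the normal directions. So for a large fixed $A$ we have $dd^cV\ge\lambda_0\omega/8$, in all directions, at points of $\Gamma\cap\{\ell>\delta/2\}$. By tameness, $V$ is psh on $\{\ell>\delta\}\cap\{N<e^{-\sqrt k}\}$.

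For large $k$ we have $V\le U-3\delta$. Hence $W=\Phi+k^{-1/2}$ on $\{\ell<2\delta\}$, and $W$ is tame. On $\{\ell>\delta\}$ we have $W\le U-\delta/2$, so $U'=\varphi$ there unless $N\le e^{2-k\delta}$. Therefore $U'$ is smooth and psh near $\overline B$. Since $\varphi\le U+Ck^{-1}\log k$,
$$v'<U'\le U+o(1),\qquad U'=\Phi+k^{-1/2}\ \text{ near }\{\ell=0\}.$$

We claim that $S_{U'}\to S_U$ weakly near $\overline B$. Let $U''$ be defined as $U'$, with $V$ replaced by $U-4k^{-1/2}$. Then $U''\to U$ uniformly, so $S_{U''}\to S_U$. On $\{\ell<4k^{-1/2}\}$ we have $U''=U'$. On $\{\ell\ge3k^{-1/2}\}$ Lemma 3.5 applies to both functions. A tame cut-off depending on $\sqrt k\,\ell$ now gives $S_{U'}-S_{U''}\to0$.

c) *Estimate of $I$.* We have $L_{U'}v'=\mu|_K+\nu'$ with $\nu'$ smooth. Let $0<\tau<\delta/4$ and divide $\overline B$ into three parts.

On $\{\ell=0\}$ we have $S_{U'}=S_U$ and $\nu'=\nu$ almost everywhere, because $dd^c\ell=0$ almost everywhere on this set.

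On $\{0<\ell\le\tau\}$ the form $dd^cv'$ is uniformly bounded. By the claim and the preceding remark, the upper limit of the mass of $|\nu'|$ there is at most $C\int_{\{0<\ell\le\tau\}}S_U\wedge\beta$. This tends to $0$ with $\tau$.

On $\{\ell\ge\tau\}$, Lemmas 3.5 and 3.6 with (8) and (9) show that the upper limit of the mass of $|\nu'|$ is at most the mass of $\nu$ there.

Altogether $\limsup\|\nu'\|\le\|\nu\|$.

d) *Estimate of $J$.* On the support of $S_{U'}$ we have $U'\le W+2/k$. On the part of this support where $\ell>\delta$ we also have $V=v'+o(1)$. Hence, on the support of $S_{U'}$,
$$U'-v'\le(\Phi-v)^++\chi|e|+o(1).$$
By Lemma 3.5 and (9), $\int_B\chi|e|\,S_{U'}\wedge\beta\to0$. The function $(\Phi-v)^+$ is continuous outside $K$, and $S_{U'}=S_U$ near $K$. Therefore
$$\limsup\int_B(U'-v')\,S_{U'}\wedge\beta\le\int_B(\Phi-v)^+S_U\wedge\beta<\eta.$$

Fix a large $k$. To make $U'$ strictly psh, add a very small multiple of $\chi_1|z|^2$, where $\chi_1$ vanishes near $K$ and equals $1$ outside a compact subset of the interior of $\{\ell=0\}$. Finally subtract the same small constant from $U'$ and $v'$, so that $U'\le U$. This gives the required pair. ∎

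**3.7. Theorem.** *For every $\eta>0$ there is $u\in\mathcal E(B)$ with $\|(dd^cu)^n-\mu\|\le\eta$.*

*Proof.* Start with $U_0=|z|^2-2$ and $v_0=-3-G_{U_0}\mu$. Proposition 3.1 gives pairs $(U_j,v_j)$ such that $U_j$ decreases to a function $u$ and
$$I(U_j,v_j)\le\eta,\qquad c(v_j)\le4,\qquad J(U_j,v_j)\to0.$$
Let $g_j=G_{U_j}\big((L_{U_j}v_j)^+\big)$. Then $-g_j-4\le v_j<U_j$, so $-2g_j<U_j$ on $\{U_j<-8\}\Subset B$. The function $\max(-2g_j,U_j)$ is $L_{U_j}$-subharmonic. It equals $U_j$ on this open set and $-2g_j$ near $\partial B$. By Stokes' formula,
$$\int_{\{U_j<-8\}}(dd^cU_j)^n\le2(1+\eta).$$
Let $w_j\in\mathcal F(B)$ solve $(dd^cw_j)^n=1_{\{U_j<-8\}}(dd^cU_j)^n$. The comparison principle gives $U_j\ge w_j-8$. Hence $u\ge(\limsup w_j)^*-8$, and $u\in\mathcal E(B)$ by 2.3 a), b).

Since $J(U_j,v_j)\to0$,
$$(dd^cU_j)^n-L_{U_j}v_j=dd^c\big((U_j-v_j)S_{U_j}\big)\to0$$
as distributions. So $L_{U_j}v_j\to(dd^cu)^n$, and the theorem follows from the lower semicontinuity of the total variation. ∎

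## 4. The range of the Monge–Ampère operator and applications

**4.1. Theorem.** *Let $\mu$ be a finite positive measure on $\Omega$ with pluripolar part $\mu_s$. The following are equivalent.*

i) *$\mu=(dd^cu)^n$ for some $u\in\mathcal F$.*

ii) *$\mu_s$ is carried by a Borel set of codimension at least two.*

iii) *For every $\psi\in\mathrm{PSH}^-(\Omega)$ equal to $-\infty$ $\mu_s$-almost everywhere, there is a pluripolar set $E$ such that $\mu_s$-almost every point lies in $Z(\psi,E)$.*

For the necessity we need two lemmas. They play the role of Bertini's theorem, producing a pluripolar "hypersurface" through $\mu_s$ with almost no part in $\{\psi=-\infty\}$. Fix balls $D\Subset D_1\Subset\Omega$ and put $\rho=h_{D_1,\Omega}$, a continuous function in $\mathcal E_0$.

**4.2. Lemma.** *Let $T=(dd^cw)^{n-1}$ with $w\in\mathcal F$ bounded. Let $m$ be a finite positive measure vanishing on pluripolar sets, and let $0\ne\phi\in\mathcal F\cap L^1(m)$. For every $\eta>0$ there are $\phi'\in\mathcal F$ with $\phi'\le\phi$ and an open set $O$ such that*
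$$\int(\phi-\phi')\,dm<\eta,\qquad C_n(O)<\eta,\qquad\int_{D_1\setminus O}dd^c\phi'\wedge T<\eta.$$

*Proof.* We may assume $m\ge\beta^n$. Let $\tau>0$ be small and $M=\tau^{-2}$. Take an open set $\Omega'\Subset\Omega$ containing $\{M\rho\le-1\}$, and continuous functions $\phi_j\in\mathcal E_0$ decreasing to $\phi$. Put $y=\max(\phi,-2M)$ and $y_j=\max(\phi_j,-2M)$.

The open sets $O_j=\Omega'\cap\{y_j>y+\tau\}$ decrease, and their capacities tend to $0$. By (2) we can fix $j$ so large that $e=2Mh_{O_j,\Omega}$ satisfies
$$\int dd^ce\wedge T<\tau,\qquad\int|e|\,dm<\tau.$$
By 2.4 and Hartogs' lemma, there is a function $k^{-1}\log|f|$ that is at most $y_j+\tau$ on $\Omega'$, and at least $y_j-\tau$ outside a set $X$ with $m(X)<1/M$. Then $g=k^{-1}\log|f|+e-2\tau$ satisfies $g\le y$ on $\Omega'$. Define
$$\phi'=\max\big(\phi+\tau M\rho,\ \min(g,\phi)+\tau\phi-\tau\big).$$

To see that $\phi'$ is psh, replace $\phi$ by $\phi_l$ in this formula. On $\{\phi_l<-M\}\cup\{M\rho>-1\}$ the maximum is its first entry. On $\Omega'\cap\{\phi_l>-2M\}$ we have $\min(g,\phi_l)=g$. These open sets cover $\Omega$, so we get psh functions decreasing to $\phi'$. Since $\phi+\tau M\rho\le\phi'\le\phi$, we have $\phi'\in\mathcal F$.

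Everywhere $\phi-\phi'\le\tau M$, and outside $X$ we have $\phi-\phi'\le|e|+\tau|\phi|+4\tau$. Hence $\int(\phi-\phi')\,dm\le C\tau$, with $C$ independent of $\tau$. In particular $\phi'$ is bounded in $L^1$, so $O=D_1\cap\{\phi'<-\tau M\}$ has capacity at most $C\tau$.

The set $D_1\setminus O$ lies in the plurifine open set $D_1\cap\{\phi'>\phi-\tau M\}$. There $\phi>-M$, $f\ne0$ and $\phi'=g+\tau\phi-\tau$. By plurifine locality and 2.3 b),
$$\int_{D_1\setminus O}dd^c\phi'\wedge T\le\int dd^ce\wedge T+\tau\int dd^c\phi\wedge T\le C\tau.\qquad∎$$

**4.3. Lemma.** *Let $\psi\in\mathrm{PSH}^-(\Omega)$ and $u\in\mathcal F$. Suppose that $\mu=(dd^cu)^n$ is carried by $D\cap\{\psi=-\infty\}$. For every $\epsilon>0$ there is a compact pluripolar set $A\subset D$, on which $\psi$ is bounded, such that $\int(1+h_{A,\Omega})\,d\mu\le6\epsilon$.*

*Proof.* We may assume $u\ne0$. Put $T=(dd^c\max(u,-t))^{n-1}$, and $\nu_\phi=dd^c\phi\wedge T$ for $\phi\in\mathcal F$. Choose $t$ and a test function $0\le\chi\le1$ on $D$ with $\int\chi\,d\nu_u>\|\mu\|-\epsilon$. Since $n\ge2$, the measure $\nu_u$ vanishes on pluripolar sets. So for large $b$ the function $p=\max(\psi/b,\rho)$ satisfies $\int|p|\,d\nu_u<\epsilon$. Put
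$$m=dd^c\rho\wedge(dd^cu)^{n-1}+dd^cp\wedge T+|dd^c\chi\wedge T|+1_{D_1}\beta\wedge T.$$
This measure is finite and vanishes on pluripolar sets, and $u\in L^1(m)$ by integration by parts. Let
$$\mathcal X=\Big\{\phi\in\mathcal F:\ \phi\le u,\ \int(u-\phi)\,dm<\epsilon\Big\}.$$
We claim that for $\phi\in\mathcal X$, $\nu=\nu_\phi|_{D_1}$, and every psh function $h$ with $\rho\le h\le0$,
$$\int\chi\,d\nu\ge\|\mu\|-2\epsilon,\qquad\int|p|\,d\nu\le2\epsilon,\qquad\int|h|\,d\nu\le\int|h|\,d\mu+\epsilon.\tag{10}$$
The first two inequalities follow by integration by parts. For the third, put $\mu'=dd^c\phi\wedge(dd^cu)^{n-1}$. By 2.3 c), $\mu'\ge\mu$. Integrating by parts again,
$$\int|h|\,d\nu_\phi\le\int|h|\,d\mu'\le\int|h|\,d\mu+\int|\rho|\,d(\mu'-\mu),$$
and the last term equals $\int(u-\phi)\,dd^c\rho\wedge(dd^cu)^{n-1}<\epsilon$.

Let $\mathcal B$ be the closure of $\{\nu_\phi|_{D_1}:\phi\in\mathcal X\}$ in the vague topology on $D_1$. Taking $h=\rho$ shows that the masses are bounded, so $\mathcal B$ is a compact metrizable space. As $|p|$ and $|h|$ are lower semicontinuous, (10) holds on all of $\mathcal B$.

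Let $\mathcal B_j$ consist of those $\nu\in\mathcal B$ for which there is an open set $O_j$ with $C_n(O_j)<2^{-j}$ and $\nu(\overline D\setminus O_j)<2^{-j}$. This set is open, and it is dense by Lemma 4.2. By Baire's theorem there is $\nu\in\bigcap\mathcal B_j$. Its restriction to $D$ is carried by $\limsup O_j$, which has outer capacity zero and so is pluripolar.

Since $p=-1$ on $D\cap\{\psi<-b\}$, (10) yields a compact pluripolar set $A\subset D\cap\{\psi\ge-b\}$ with $\nu(A)\ge\|\mu\|-5\epsilon$. The extremal functions of shrinking open neighbourhoods of $A$ increase to $h_{A,\Omega}$. Applying (10) to them gives $\nu(A)\le\int|h_{A,\Omega}|\,d\mu+\epsilon$. ∎

*Proof of Theorem 4.1.* i)⇒iii). Let $D\Subset\Omega$ run through the balls with rational centre and radius. By 2.3 c), $\mu_s|_D$ is the Monge–Ampère measure of a function in $\mathcal F$. Lemma 4.3 with $\epsilon=1/j$ gives sets $A_{D,j}$. For $\mu_s$-almost every $x\in D$ we have $\inf_jh_{A_{D,j},\Omega}(x)=-1$. So $E=\bigcup A_{D,j}$ has the required property.

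iii)⇒ii). By Josefson's theorem, such a function $\psi$ exists.

ii)⇒i). Call a Borel set $X$ *admissible* if $\mu_s|_X\le(dd^cw)^n$ for some $w\in\mathcal F$. Finite unions of admissible sets are admissible. We show that every Borel set $X$ with $\mu_s(X)>0$ has an admissible subset of positive measure.

Choose a compact set $K\subset X\cap Z(\psi,E)$ of positive measure, contained in a ball $B\Subset\Omega$. After scaling, Theorem 3.7 gives $u\in\mathcal E(B)$ such that $(dd^cu)^n$ is not singular to $\mu_s|_K$. Multiplying $u$ by a constant, we get $(dd^cu)^n\ge\mu_s|_{X'}$ for some $X'\subset K$ of positive measure. We may assume $u\in\mathcal F(B)$ without changing it near $K$. By 2.3 d) and c), $X'$ is admissible.

It follows that there are admissible sets $\emptyset=X_0\subset X_1\subset\cdots$ with $\mu_s(\Omega\setminus X_j)\le2^{-j}$ for $j\ge1$. By 2.3 a), c), there are $u_j\in\mathcal F$ with
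$$(dd^cu_0)^n=\mu-\mu_s,\qquad(dd^cu_j)^n=\mu_s|_{X_j\setminus X_{j-1}}\quad(j\ge1).$$
The $n$-th roots of their masses are summable. By (2), the partial sums of $w=\sum u_j$ have bounded masses. Hence $w\in\mathcal F$ and $(dd^cw)^n\ge\mu$. The subsolution theorem gives i). ∎

Thus the second term in the decomposition of [KH] is restricted only by the set that carries it.

**4.4. Corollary.** *Let $u_1,\dots,u_n\in\mathcal F$. The pluripolar part of $dd^cu_1\wedge\dots\wedge dd^cu_n$ is carried by a Borel set on which every finite positive measure is of the form $(dd^cu)^n$ with $u\in\mathcal F$.*

*Proof.* Apply i)⇒ii) to $(dd^c(u_1+\dots+u_n))^n$, and then ii)⇒i). ∎

**4.5. Corollary.** *Let $P_1\subset\mathbb C^p$ and $P_2\subset\mathbb C^{n-p}$ be pluripolar, where $1\le p<n$. Every finite positive measure carried by $\Omega\cap(P_1\times P_2)$ equals $(dd^cu)^n$ for some $u\in\mathcal F$.*

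*Proof.* Take $\psi(z',z'')=\psi_2(z'')$, negative on $\Omega$, with $\psi_2=-\infty$ on $P_2$. Take $E=\Omega\cap(P_1\times\mathbb C^{n-p})$. For $x\in\Omega\cap(P_1\times P_2)$, the submean value inequality on $\{x'\}\times B(x'',r)$ shows that $x\in Z(\psi,E)$. ∎

In the other direction, condition iii) gives an obstruction that needs no symmetry of the solution.

**4.6. Theorem.** *Let $u\in\mathcal E$ and $\psi\in\mathrm{PSH}^-(\Omega)$, and let $v$ be a bounded psh function. Then $1_{\{u=-\infty\}}(dd^cu)^n$ and $\sigma=dd^c\psi\wedge(dd^cv)^{n-1}$ are mutually singular.*

*Proof.* It suffices to prove this on the ball $D$, so we may assume $u\in\mathcal F$. Replacing $v$ by $\max(v-C,C'\rho)$, we may also assume that $v\in\mathcal E_0$ and that $(dd^cv)^n$ has compact support. Then $\int|\psi|(dd^cv)^n<\infty$.

Let $A\Subset\Omega$ be a pluripolar subset of $\{\psi\ge-b\}$, and let $O\Subset\Omega$ be an open neighbourhood of $A$. The set $O'=O\cap\{\psi>-b-1\}$ is plurifine open. So $H=h_{O',\Omega}$ belongs to $\mathcal E_0$, and $H\le h_{A,\Omega}$. The measure $(dd^cH)^n$ vanishes on the open set $\{\psi<-b-1\}$.

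Approximate $\psi$ from above in $\mathcal E_0$, integrate by parts and use (2). This gives
$$\int|H|\,d\sigma\le\int|\psi|\,dd^cH\wedge(dd^cv)^{n-1}\le\big((b+1)C_n(O)\big)^{1/n}\Big(\int|\psi|(dd^cv)^n\Big)^{1-1/n}.$$
Since $C_n(O)$ can be made arbitrarily small, $h_{A,\Omega}=0$ $\sigma$-almost everywhere. Hence $\sigma$ does not charge pluripolar subsets of $\{\psi>-\infty\}$, and $Z(\psi,E)$ is $\sigma$-null for every pluripolar $E$.

Let $\mu$ be a positive measure dominated by both measures in the statement. Then $\mu$ is carried by $\{\psi=-\infty\}$, and by 2.3 c) it satisfies i) of Theorem 4.1. By iii) it is carried by some $Z(\psi,E)$, so $\mu=0$. ∎

*Remark.* The proof of ii)⇒i) shows that it is enough to find subsolutions locally, on countably many Borel pieces. So both applications can be used in local holomorphic coordinates, where they settle the question on submanifolds raised in [ACH]. In codimension at least two, every finite positive measure is in the range. On a smooth hypersurface, a finite positive measure is in the range exactly when it is carried by a set that is locally pluripolar in the hypersurface. For the necessity one takes $\psi=\log|z_n|$ and uses the decomposition in Theorem 6.3 of [Ce1].

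## References

[ACCH] P. Åhag, U. Cegrell, R. Czyż and P. H. Hiep, *Monge–Ampère measures on pluripolar sets*, J. Math. Pures Appl. **92** (2009), 613–627.

[ACH] P. Åhag, U. Cegrell and P. H. Hiep, *Monge–Ampère measures on subvarieties*, J. Math. Anal. Appl. **423** (2015), 94–105.

[BT1] E. Bedford and B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. **149** (1982), 1–40.

[BT2] E. Bedford and B. A. Taylor, *Fine topology, Šilov boundary, and $(dd^c)^n$*, J. Funct. Anal. **72** (1987), 225–251.

[Be] R. Berman, *From Monge–Ampère equations to envelopes and geodesic rays in the zero temperature limit*, Math. Z. **291** (2019), 365–394.

[Bl] Z. Błocki, *The domain of definition of the complex Monge–Ampère operator*, Amer. J. Math. **128** (2006), 519–530.

[CKNS] L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck, *The Dirichlet problem for nonlinear second-order elliptic equations II*, Comm. Pure Appl. Math. **38** (1985), 209–252.

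[Ce1] U. Cegrell, *Pluricomplex energy*, Acta Math. **180** (1998), 187–217.

[Ce2] U. Cegrell, *The general definition of the complex Monge–Ampère operator*, Ann. Inst. Fourier **54** (2004), 159–179.

[CZ] U. Cegrell and A. Zeriahi, *Subextension of plurisubharmonic functions with bounded Monge–Ampère mass*, C. R. Math. Acad. Sci. Paris **336** (2003), 305–308.

[De] J.-P. Demailly, *Mesures de Monge–Ampère et mesures pluriharmoniques*, Math. Z. **194** (1987), 519–564.

[DGZ] S. Dinew, V. Guedj and A. Zeriahi, *Open problems in pluripotential theory*, arXiv:1511.00705.

[DH] T. D. Do and P. H. Hiep, *Comparison principles for Monge–Ampère measures on pluripolar sets*, arXiv:2604.19347.

[Do] S. K. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. **44** (1996), 666–705.

[Ga] B. Gaveau, *Méthodes de contrôle optimal en analyse complexe I*, J. Funct. Anal. **25** (1977), 391–411.

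[Hö] L. Hörmander, *Notions of convexity*, Birkhäuser, 1994.

[KH] N. V. Khue and P. H. Hiep, *Some properties of the complex Monge–Ampère operator in Cegrell's classes and applications*, arXiv preprint (2007).

[Le] P. Lelong, *Fonction de Green pluricomplexe et lemmes de Schwarz dans les espaces de Banach*, J. Math. Pures Appl. **68** (1989), 319–347.

[LX] L. Li and M. Xia, *A counterexample to the zero-mass conjecture*, arXiv:2607.26549.

[Ya] H. Yamaguchi, *Sur une uniformité des surfaces constantes d'une fonction entière de deux variables complexes*, J. Math. Kyoto Univ. **13** (1973), 417–433.
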